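\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\im}{i_{-\infty}}
\DeclareMathOperator{\dv}{div}

\title{\textbf{Global convergence to the traveling waves\\ of an FKPP-type model for self-organized growth}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract}: Hannezo et al.\ modeled branching morphogenesis by a reaction-diffusion system of active and inactive particles. Kreten classified its traveling waves, and observed numerically that localized initial data always select the slowest invading one. We prove this in every dimension $n$, although the system has no comparison principle. Every solution that starts from non-negative localized data with some active particles converges to the critical front, located at $|x|=2t-\frac{n+2}{2}\log t+x_\infty(x/|x|)$. The density of the tissue left behind tends to $2$. We also classify the fronts among entire solutions, and show that they are stable against perturbations of any size. All results extend to inactive particles with diffusivity $d\le1$, with a different final density. The main tool is a Lyapunov functional that uses nothing about the solution except its sign.

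\medskip
\noindent\textbf{Key words}: Branching morphogenesis, traveling wave, front selection, logarithmic delay, Liouville theorem, Lyapunov functional.\\
\textbf{MSC2020}: 35K57, 35C07, 35B40, 35B53, 92C15.

\section{Motivation and result}

Many glands develop as branched networks, whose tips advance and split until they run into existing tissue. Hannezo \textit{et al.} \cite{H} described this process by a density $A$ of active particles and a density $I$ of inactive ones:
\begin{equation}\label{PDE}
\begin{aligned}
A_t&=\Delta A+A-A(A+I),\\
I_t&=d\,\Delta I+A(A+I)+rA.
\end{aligned}
\end{equation}
Their model is the case $d=0$. Throughout this paper, $x\in\R^n$, $r\ge0$ and $d\in[0,1]$. Initial data $A_0,I_0$ are non-negative, bounded and continuous. An \textit{invading front} with speed $c>0$ is a bounded, non-negative solution of
\begin{equation}\label{WAVE}
a''+ca'+a-a(a+i)=0,\qquad d\,i''+ci'+a(a+i)+ra=0,
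\end{equation}
such that $a\not\equiv0$ and $(a,i)\to(0,0)$ as $z\to+\infty$. All other waves found in \cite{K1} are rescaled invading fronts, see Appendix \ref{resc}.

For $d=0$, Kreten \cite{K1} determined all bounded non-negative traveling waves. His simulations suggested that compactly supported data always lead to the \textit{critical} front, the one with $c=2$. In \cite{K2}, he constructed invading fronts for $0<d<\min\{1,3c/2,c^2/(2r+2)\}$. For these $d$, he proved that small perturbations of the critical front decay like $t^{-3/2}$, under an assumption on the discrete spectrum that he checked numerically. The general selection theorems of Avery and Scheel \cite{AS} and Avery \cite{Av} are also local in the data, and also assume spectral stability. To our knowledge, no global convergence result is known for System \eqref{PDE}. The obstacle, as noted in \cite{K2}, is the lack of a comparison principle.

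We first extend the classification of \cite{K1} from solutions of the ODE to entire solutions of the PDE. For $c\ge2$, set
\[
\gamma:=c/2,\qquad \lambda:=\gamma-\sqrt{\gamma^2-1}\in(0,1].
\]

\begin{theorem}[Rigidity]\label{T1}
An invading front exists if and only if $c\ge2$, and it is unique up to translation. The function $i$ decreases from a limit $\im\in(1,2]$, where $\im=2$ if and only if $d=0$. We can fix the translation such that, as $z\to+\infty$,
\[
a(z)\sim ze^{-z}\quad(c=2),\qquad a(z)\sim e^{-\lambda z}\quad(c>2).
\]
Moreover, let $A,I\ge0$ solve \eqref{PDE} on $\R\times\R^n$, and set $z=x_1-ct$. Assume that for some $C$ and some $\nu\in(0,\lambda)$,
\begin{equation}\label{hyp}
A\le C\ \text{ and }\ I\le Ce^{-\nu z}\ \text{ everywhere},\qquad A\le Ca(z)\ \text{ for }z\ge0.
\end{equation}
Then either $A=I=0$, or $(A,I)=(a,i)(z-z_0)$ for some $z_0\in\R$.
\end{theorem}

Our main result shows that the growth process selects the critical front.

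\begin{theorem}[Selection]\label{T2}
Let $A_0\not\equiv0$ and $A_0+I_0\le Ce^{-\beta|x|}$ for some $\beta>1$. Let $(a,i)$ be the critical front. There is a continuous function $x_\infty$ on the unit sphere such that, with
\[
\xi:=|x|-2t+\frac{n+2}{2}\log t-x_\infty\Big(\frac{x}{|x|}\Big),
\]
it holds that
\[
\lim_{t\to\infty}\,\sup_{x\ne0}|A(t,x)-a(\xi)|=0,\qquad
\lim_{R\to\infty}\limsup_{t\to\infty}\sup_{|x|\ge R}|I(t,x)-i(\xi)|=0.
\]
If $d>0$, then $I-i(\xi)\to0$ uniformly in $x\neq0$. If $d=0$, then $I(t,\cdot)$ increases to a bounded function $I_\infty$, and $I_\infty(x)\to2$ as $|x|\to\infty$.
\end{theorem}

For $d=0$, a neighborhood of the origin has to be excluded from the statement about $I$, since $I\ge I_0$ for all times. Finally, every invading front attracts large perturbations.

\begin{theorem}[Stability]\label{T3}
Let $n=1$, $c\ge2$, $z=x-ct$, and set $u=e^{\gamma z}(A-a)$, $v=e^{\gamma z}(I-i)$.
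\begin{enumerate}
\item[(i)] If $u(0),v(0)\in L^2\cap L^\infty$, then $\|(u,v)(t)\|_\infty\to0$ and
\[
\|(u,v)(t)\|_2\le Ce^{-\eta t}\|(u,v)(0)\|_2 .
\]
Here $\eta=0$ for $c=2$ and $\eta>0$ for $c>2$. The constants depend only on $c,d,r$ and $\sup A_0$.
\item[(ii)] The linearization at the front has no eigenvalue with non-negative real part in the space $(u,v)\in L^2\times L^2$.
\item[(iii)] If $c>2$, $I_0\le Ce^{-\lambda x}$ and $e^{\lambda x}A_0(x)\to\alpha\in(0,\infty)$ as $x\to+\infty$, then $(A,I)\to(a,i)(z-\lambda^{-1}\log\alpha)$, uniformly on every half-line $z\ge-L$.
\end{enumerate}
\end{theorem}

The weighted spaces of \cite{K1,K2} embed into the one in (ii). Hence (ii) rules out the unstable eigenvalues whose absence was tested numerically there.

\section{Outline of the paper}

We construct the fronts in Section \ref{S3} and the Lyapunov functional in Section \ref{S4}. Theorem \ref{T1} is proved in Section \ref{S5}. We locate the front in Section \ref{S6} and complete the proof of Theorem \ref{T2} in Section \ref{S7}. Three standard linear estimates, (L1)--(L3), are collected in Appendix \ref{lin}.

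\subsection{The total density}
Set $S:=A+I$ and $\kappa:=1-d$. The collision terms cancel in the sum of the two equations:
\begin{equation}\label{Seq}
A_t=\Delta A+A-SA,\qquad S_t=d\,\Delta S+\kappa\Delta A+(1+r)A .
\end{equation}
The second equation is linear. With $s:=a+i$, the only nonlinearity splits as
\[
SA-sa=S(A-a)+a(S-s).
\]
The first summand damps the perturbation because $S\ge0$. The second one is linear in the perturbation, and its coefficient is the known wave. We show that it is dominated by the diffusion, once we pass to a suitable time integral of $A-a$. Integrating in time is a classical device for epidemic models, see e.g.\ \cite{BRR}, and the exponential weight goes back to Sattinger \cite{Sa}.

\subsection{From rigidity to convergence}
Ahead of the front, the equation for $A$ is close to a heat equation with an absorbing boundary. This determines the position of the front. Every limit of the solution along that position satisfies \eqref{hyp}, so it is a wave. For the scalar FKPP-equation, this strategy is due to Hamel, Nolen, Roquejoffre and Ryzhik \cite{HNRR,NRR}, and the corresponding Liouville theorem to Berestycki and Hamel \cite{BH}.

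We use freely that solutions are global, non-negative and bounded on finite time intervals, and that $A\le1+Ce^{-t}$ by comparison with the logistic ODE. Solutions are continuous, with $A\in W^{2,1}_{p,\rm loc}$ for all $p<\infty$, and differential identities hold almost everywhere or in distributions.

\section{Construction and shape of the fronts}\label{S3}

Fix $c\ge2$. We write $p:=a'/a$, and invert the operator $d\partial_z+c$ by
\[
Gf(z):=\int_0^\infty e^{-c\tau}f(z-\tau d)\dd\tau .
\]

\begin{proposition}\label{front}
There is an invading front with $a,i>0$ and $i'<0$ that satisfies
\begin{equation}\label{shape}
|a'|\le a,\qquad 0<-s'\le(1+r)a\le\tfrac23 .
\end{equation}
It has $\im\in(1,2]$, and $\im=2$ if and only if $d=0$.
\end{proposition}

\begin{proof}
We write \eqref{WAVE} in terms of $(a,s)$ and truncate it:
\begin{equation}\label{trunc}
a''+ca'=(s^+-1)a,\qquad d\,s''+cs'=-F,\qquad F:=\kappa a''+(1+r)a .
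\end{equation}
For $\omega\in(1,2]$, the fixed point $(a,s)=(0,\omega)$ has exactly one eigenvalue $\mu$ with positive real part. It solves $\mu^2+c\mu=\omega-1$, so $\mu<1/c\le\frac12$. We follow the branch $a>0$ of the unstable manifold, which depends continuously on $\omega$. Along it, $-s'=GF$ and
\begin{equation}\label{ric}
p'=s^+-(p+\lambda)(p+1/\lambda),\qquad p(-\infty)=\mu .
\end{equation}
Hence $p\ge-\lambda$, and $a$ stays positive.

\textbf{Step 1: bounds.} Let $h:=a''/a=p'+p^2$, so $h(-\infty)=\mu^2$. Assume that $h\ge-\frac14$ on $(-\infty,z_0]$. On this interval, $F\ge\frac{3+d}{4}(1+r)a$, and so $s'<0$. Since
\[
p''+(2p+c)p'=(s^+)'\le0,\qquad 2p+c\ge0,\qquad p'(-\infty)=0,
\]
we get $p'\le0$. Thus $p\le\mu$ and $h\le p^2\le1$. The bounds $-\lambda\le p\le\mu\le c/4$ give
\[
\frac{4a}{c(4+d)}\le Ga\le\frac{a}{c-d\lambda}\le\frac{a}{1+\kappa}.
\]
Together with $F\le(1+\kappa)(1+r)a$, this yields
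\begin{equation}\label{twos}
\frac{3}{4c}(1+r)a\le-s'\le(1+r)a .
\end{equation}
We integrate the equation for $a$ and use the left inequality:
\[
a'+ca=\int_{-\infty}^z(s^+-1)a\le\frac{4c}{3(1+r)}\cdot\frac{(\omega-1)^2}{2}\le\frac{2c}{3(1+r)} .
\]
Therefore $(1+r)a\le\frac23$ on $(-\infty,z_0]$.

Suppose now that $h$ reaches $-\frac14$ for the first time at $z_0$, and let $p_0=p(z_0)$. As $p$ is monotone, $p^2\le\frac14+p_0^2$ up to $z_0$. Thus $F\le\frac23(\frac54+p_0^2)$ there. From $h=s^+-1-cp$, the left derivative at $z_0$ satisfies
\[
h'=(s^+)'+c\,(p_0^2-h)\ge-\tfrac{2}{3c}\big(\tfrac54+p_0^2\big)+c\big(\tfrac14+p_0^2\big)>0,
\]
a contradiction. So the trajectory is global, and all the above bounds hold on $\R$.

\textbf{Step 2: the limit at $+\infty$.} If $p\ge0$ everywhere, then $s\to-\infty$ by \eqref{twos}, and eventually $p'\le-1$ by \eqref{ric}. This is impossible. Hence $p$ becomes negative. Since $p$ is monotone, $a$ decays exponentially, locally uniformly in $\omega$. By \eqref{twos}, the limit $s_\infty(\omega):=s(+\infty)$ is finite and continuous in $\omega$. Moreover,
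\begin{equation}\label{mass}
\int_\R(s^+-1)\,a=0,\qquad\text{and in particular }s_\infty<1 .
\end{equation}

\textbf{Step 3: shooting.} If $s_\infty\le0$, then \eqref{twos} and \eqref{mass} give
\[
\tfrac12\le(1+r)\int_\R(1-s^+)^+a=(1+r)\int_\R(s-1)^+a\le\tfrac{2c}{3}(\omega-1)^2 .
\]
So $s_\infty>0$ for $\omega$ close to $1$.

Whenever $s_\infty\ge0$, we can argue as in the mass balance of \cite{K1}. Let $f=Ga$, so that $a=d\,f'+cf$ and $-s'=\kappa f''+(1+r)f$. Then $\int(s-1)f''=-\int s'f'=0$, and so
\[
(1+r)\int(s-1)f=-\int(s-1)s'=\tfrac12\big[(\omega-1)^2-(1-s_\infty)^2\big].
\]
Now \eqref{mass} reads $c\int(s-1)f+d\int|s'|f=0$. Thus $s_\infty\le2-\omega$, with equality if and only if $d=0$. In particular, $s_\infty(2)$ cannot be positive.

By continuity, $s_\infty(\omega)=0$ for some $\omega\in(1,2]$. For this trajectory $s>0$, so $a$ and $i:=s-a$ solve \eqref{WAVE}. Finally, $-i'=G[a(s+r)]>0$ and $i(+\infty)=0$ imply $i>0$.
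\end{proof}

\begin{lemma}[Tails]\label{tails}
There is no invading front with $c<2$. Any invading front with $c\ge2$ satisfies $s\le C_\nu e^{-\nu z}$ for all $\nu\in(0,\lambda)$. There are $\alpha,\epsilon>0$ such that, as $z\to+\infty$,
\[
e^{z}a=\alpha z+O(1)\quad(c=2),\qquad e^{\lambda z}a=\alpha+O(e^{-\epsilon z})\quad(c>2).
\]
\end{lemma}

\begin{proof}
Since $s\to0$, the function $a$ would oscillate if $c<2$. For $c\ge2$, the function $w=e^{\lambda z}a>0$ vanishes at $-\infty$ and solves
\[
w''+(c-2\lambda)w'=sw>0 .
\]
Hence $w'>0$, that is $p>-\lambda$. Then \eqref{ric} gives $p\to-\lambda$. As $i$ is bounded, $-i'=G[a(s+r)]$, and the bound on $s$ follows. Thus $sw$ decays exponentially, and integration gives the expansions. We have $\alpha>0$ because $w$ is increasing, and convex if $c=2$.
\end{proof}

From now on, $(a,i)$ is the front of Proposition \ref{front}, translated such that $\alpha=1$.

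\section{A Lyapunov functional}\label{S4}

\subsection{The dissipation inequality}
We work in the frame that moves with velocity $ce_1$, and call its first coordinate $z$. Let
\[
u:=e^{\gamma z}(A-a),\qquad \sigma:=e^{\gamma z}(S-s).
\]
By \eqref{Seq},
\begin{equation}\label{usig}
u_t=\Delta u-(\gamma^2-1+S)u-a\sigma,\qquad \sigma_t=\M\sigma+\PP u,
\end{equation}
with the constant coefficient operators
\[
\M:=d\Delta+2\gamma\kappa\,\partial_z-(1+\kappa)\gamma^2,\qquad
\PP:=\kappa(\Delta-2\gamma\partial_z+\gamma^2)+1+r .
\]
In every $L^p$, the norm of $e^{t\M}$ is at most $e^{-(1+\kappa)\gamma^2t}$. Let $\varphi$ be a solution of
\begin{equation}\label{phi}
\varphi_t=\M\varphi+u .
\end{equation}
As $\M$ and $\PP$ commute, $\sigma_1:=\sigma-\PP\varphi$ solves $\partial_t\sigma_1=\M\sigma_1$. We define
\begin{gather*}
q:=ag,\qquad g:=1+r+\kappa(s+\gamma^2-1)\ge1,\\
\E:=\tfrac12u^2+\tfrac12q\varphi^2+\tfrac13|\nabla\varphi|^2,\qquad
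D:=|\nabla u|^2+|\nabla\varphi|^2+d|\nabla^2\varphi|^2+a\varphi^2 .
\end{gather*}

\begin{proposition}\label{lyap}
There are $\delta,C>0$, depending only on $c,d,r$, and a vector field $J$ with $|J|\le C(D+au^2)$, such that
\begin{equation}\label{diss}
\E_t\le\dv(u\nabla u+J)-\delta D-(\gamma^2-1+S)u^2-au\sigma_1 .
\end{equation}
\end{proposition}

\begin{proof}
Using $a''+ca'=(s-1)a$, we find
\[
au\,\PP\varphi=\kappa\dv\big(au\nabla\varphi-(a'+ca)u\varphi\,e_1\big)-\kappa a\nabla u\cdot\nabla\varphi+\kappa(a'+ca)\varphi u_z+qu\varphi .
\]
From \eqref{phi}, we get
\begin{align*}
qu\varphi&=\tfrac12(q\varphi^2)_t-\dv\big(d\,q\varphi\nabla\varphi+\gamma\kappa q\varphi^2e_1\big)\\
&\quad+d\,q|\nabla\varphi|^2+d\,q'\varphi\varphi_z+\big(\gamma\kappa q'+(1+\kappa)\gamma^2q\big)\varphi^2,\\
\tfrac12\partial_t|\nabla\varphi|^2&=\dv\big(d\,\nabla^2\varphi\nabla\varphi+\gamma\kappa|\nabla\varphi|^2e_1\big)-d|\nabla^2\varphi|^2-(1+\kappa)\gamma^2|\nabla\varphi|^2+\nabla u\cdot\nabla\varphi .
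\end{align*}
We multiply the equation for $u$ by $u$, and collect these three divergences in $J$. The bound on $J$ follows from $|a'|\le a\le q\le Ca$. The result is
\[
\E_t=\dv(u\nabla u+J)-(\gamma^2-1+S)u^2-\tfrac{2d}{3}|\nabla^2\varphi|^2-au\sigma_1-Q,
\]
where
\begin{align*}
Q={}&|\nabla u|^2-\big(\kappa a+\tfrac23\big)\nabla u\cdot\nabla\varphi+\tfrac23(1+\kappa)\gamma^2|\nabla\varphi|^2+\kappa(a'+ca)\varphi u_z\\
&+d\,q|\nabla\varphi|^2+d\,q'\varphi\varphi_z+\big(\gamma\kappa q'+(1+\kappa)\gamma^2q\big)\varphi^2 .
\end{align*}

Let $\ell:=q'/q=p+\kappa s'/g$. By \eqref{shape}, we have $|p|\le1$, $p-\frac23\le\ell\le p$ and $a^2\le\frac23q$. Also $\kappa a+\frac23\le\frac23(1+\kappa)$. Young's inequality gives
\begin{align*}
\big(\kappa a+\tfrac23\big)|\nabla u||\nabla\varphi|&\le\tfrac13|\nabla u|^2+\tfrac23(1+\kappa)|\nabla\varphi|^2,\\
\kappa|(a'+ca)\varphi u_z|&\le\tfrac23u_z^2+\tfrac{\kappa}{4}(p+2\gamma)^2q\varphi^2,\\
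d\,|q'\varphi\varphi_z|&\le d\,q\varphi_z^2+\tfrac d4\ell^2q\varphi^2 .
\end{align*}
Since $1+\kappa=d+2\kappa$ and $\gamma\ge1$, we obtain
\[
Q\ge\Big[d\Big(\gamma^2-\frac{\ell^2}{4}\Big)+\kappa\Big(\gamma^2+\gamma(\ell-p)-\frac{p^2}{4}\Big)\Big]q\varphi^2
\ge\Big[\frac{11}{36}d+\frac1{12}\kappa\Big]q\varphi^2\ge\frac{q\varphi^2}{12}.
\]
If we use the weights $\frac12|\nabla u|^2$ and $\frac14u_z^2$ in the first two Young inequalities instead, we get
\[
Q\ge\tfrac14|\nabla u|^2+\tfrac29|\nabla\varphi|^2-Cq\varphi^2 .
\]
A convex combination of the two lower bounds proves the claim.
\end{proof}

\subsection{Stability against large perturbations}

\begin{proof}[\textbf{Proof of Theorem \ref{T3} (i) and (ii)}]
(i) Note that $\sigma=u+v$ and
\begin{equation}\label{veq}
v_t=\M v+Av+(r+s+A)u .
\end{equation}
On finite time intervals, $(u,v)$ thus solves a linear system with bounded coefficients. It stays in $L^2\cap L^\infty$, and we may integrate \eqref{diss} over $\R$.

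We choose $\varphi(0)=0$, so that $\|\sigma_1(t)\|_2\le e^{-t}\|\sigma(0)\|_2$. For $E=\int\E\dd z$, the inequality $S\ge0$ gives
\[
E'\le-\tfrac\delta2\|u_z\|_2^2-2\eta E+\sqrt{2E}\,e^{-t}\|\sigma(0)\|_2 .
\]
Here $\eta=0$ if $c=2$, and we can take some $\eta\in(0,1)$ if $c>2$. This proves the $L^2$-bound for $u$, and shows that $\int_0^\infty\|u_z\|_2^2\dd t<\infty$.

If $(1+\kappa)\gamma^2>1$, then \eqref{veq} and $A\le1+Ce^{-t}$ yield an $\epsilon>0$ such that
\begin{equation}\label{vest}
\|v(t)\|\le Ce^{-\epsilon t}\|v(0)\|+C\int_0^te^{-\epsilon(t-\tau)}\|u(\tau)\|\dd\tau
\end{equation}
in $L^2$ and in $L^\infty$. The remaining case is $d=1$, $c=2$. Then $\PP=1+r$, and \eqref{usig} gives \eqref{vest} with $\sigma$ in place of $v$. The $L^2$-bound for $v$ follows, possibly with a smaller $\eta$.

Next, $\|u\|_\infty^2\le2\|u\|_2\|u_z\|_2$ implies $\int_0^\infty\|u\|_\infty^4\dd t<\infty$. Kato's inequality $|u|_t\le|u|_{zz}+|\sigma|$ and the $L^2$-bound for $\sigma$ give
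\[
\|u(t)\|_\infty\le\|u(t')\|_\infty+C(t-t')^{3/4}\qquad\text{for }t'<t .
\]
Together, these force $\|u\|_\infty\to0$. By \eqref{vest}, also $\|v\|_\infty\to0$.

(ii) The linearization is \eqref{usig} with $s$ in place of $S$. Let $(u,\sigma)$ be an eigenfunction with eigenvalue $\Lambda$, where $\operatorname{Re}\Lambda\ge0$. Set $\varphi=(\Lambda-\M)^{-1}u$, so that $\sigma=\PP\varphi$. We apply \eqref{diss} to the real and imaginary parts of $e^{\Lambda t}(u,\varphi)$ and add. This gives $0\le2E\operatorname{Re}\Lambda\le-\delta\|u_z\|_2^2$. Hence $u=0$ and $\sigma=0$.
\end{proof}

\section{Rigidity of the fronts}\label{S5}

In this section, $(A,I)$ is an entire solution that satisfies \eqref{hyp}, written in the moving frame. Note that $S\le Ce^{-\nu z}$ everywhere.

\begin{lemma}\label{match}
Either $A=I=0$, or after a translation, $u$ and $\sigma$ are bounded on $\R\times\R^n$.
\end{lemma}

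\begin{proof}
The function $W=e^{\lambda z}A$ solves $W_t=\Delta W+(c-2\lambda)W_z-SW$, and $0\le SW\le Ce^{-\epsilon|z|}$ for some $\epsilon>0$.

\textbf{Step 1: the tail for $c=2$.} Let $P_\tau$ be the Dirichlet heat semigroup of $\{z>0\}$, and set $H_T(t)=P_{t+T}W(-T)$. By (L3), $|W-H_T|\le C$ for $z\ge0$. Since $W\le C(1+z)$ there, we have
\[
0\le H_T\le Cz\big(1+(t+T)^{-1/2}\big).
\]
A subsequence converges as $T\to\infty$. The odd extension of the limit is an entire solution of the heat equation bounded by $C|z|$, so it equals $\alpha z$ for some $\alpha\ge0$. Hence $|W-\alpha z|\le C$ for $z\ge0$.

If $\alpha=0$, then $W$ is a bounded subsolution of the heat equation with $W\le Ce^z$. Letting $T\to\infty$ in $W(t)\le e^{T\Delta}W(t-T)$ gives $\sup W\le\frac12\sup W$. So $A=0$.

\textbf{Step 2: the tail for $c>2$.} Let
\[
Z(t):=\int_0^\infty e^{\tau(\Delta+(c-2\lambda)\partial_z)}(SW)(t-\tau)\dd\tau .
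\]
By (L1), $Z$ is bounded. If we take $\epsilon<c-2\lambda$, then also $Z\le Ce^{-\epsilon z}$. The function $W+Z$ is a bounded entire solution of the heat equation with constant drift, so it is a constant $\alpha\ge0$. Again, $\alpha=0$ implies $A=0$.

\textbf{Step 3: comparison with the front.} If $A=0$, then $I=0$ by (L2). Otherwise, we translate such that $\alpha=1$. Let $B=A-a$, $Y=I-i$ and $H=SA-sa=SB+a(B+Y)$. Then
\[
B_t=\Delta B+cB_z+B-H,\qquad Y_t=d\Delta Y+cY_z+rB+H .
\]
For $z\le0$, all of $B,Y,H$ are $O(e^{-\nu z})$. By Lemma \ref{tails} and the previous steps, $|B|+|H|\le Ce^{-\nu_1z}$ everywhere, where $\nu_1=1$ if $c=2$, and $\nu_1\in(\lambda,\gamma]$ if $c>2$. Since $|Y|\le Ce^{-\nu z}$, (L2) gives $|Y|\le Ce^{-\nu_1z}$.

If $\nu_1<\gamma$, then $|H|\le Ce^{-\nu_2z}$ with $\nu_2=\min\{\nu_1+\nu,\gamma\}$. By (L2), the same bound holds for $B$, and then for $Y$. After finitely many repetitions we reach the exponent $\gamma$.
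\end{proof}

The bounded functions $u,\sigma$ need not have finite energy. We therefore localize with a backward heat kernel, as in the monotonicity formula of Giga and Kohn \cite{GK}.

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
Existence is Proposition \ref{front}. By Lemma \ref{tails}, every invading front has $c\ge2$ and satisfies \eqref{hyp}, so uniqueness follows from the last claim. By Lemma \ref{match}, it remains to show that $u=\sigma=0$ if both are bounded.

\textbf{Step 1: preparations.} The term $Su$ is bounded: for $z\le0$, write it as $(e^{\gamma z}S)(A-a)$. Hence $u_t-\Delta u$ is bounded, and so is $\nabla u$. We choose
\[
\varphi(t)=\int_0^\infty e^{\tau\M}u(t-\tau)\dd\tau .
\]
Then $\varphi$ and $\nabla\varphi$ are bounded, and so is $\nabla^2\varphi$ if $d>0$. Every mollification of $\sigma_1$ is a bounded entire solution of $w_t=\M w$. Thus $\sigma_1=0$.

Since $u$ is bounded, there is an $L$ such that $A\ge a/2$ for $z\ge L$. Since $I_t-d\Delta I-cI_z\ge A^2$, (L1) gives $I\ge\frac1{4c}\int_L^\infty a^2$ for $z\le L$. Therefore $S\ge\epsilon a$ everywhere. With the bounded function $\tilde D:=D+au^2$ and a smaller $\delta$, Proposition \ref{lyap} becomes
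\[
\E_t\le\dv(u\nabla u+J)-\delta\tilde D,\qquad |J|+\big(\E-\tfrac12u^2\big)\le C\tilde D .
\]

\textbf{Step 2: Gaussian localization.} Fix $t_0$ and a large $N$. For $t\le t_0$, let
\[
\tau=N+t_0-t,\qquad\rho=(4\pi\tau)^{-n/2}e^{-|x|^2/4\tau},\qquad E(t)=\int\rho\,\E\dd x .
\]
The function $E$ is bounded. Since $\rho_t+\Delta\rho=0$, the terms $\frac12u^2$ and $u\nabla u$ cancel:
\[
E'\le\int\big(C|\rho_t|+C|\nabla\rho|-\delta\rho\big)\tilde D\dd x .
\]
For a small $\epsilon_1>0$ and large $N$, the bracket is at most $-\delta\rho/2$ on $\{|x|\le\epsilon_1\tau\}$. The complement of this ball contributes $O(e^{-\epsilon_2\tau})$ for some $\epsilon_2>0$.

Now fix the transversal variables, and let $\rho_1$ be the factor of $\rho$ that depends on $z$. The Gaussian Poincar\'e inequality, applied to the odd extension from each half-line, gives
\[
\int\rho_1(u-u|_{z=0})^2\dd z\le2\tau\int\rho_1u_z^2\dd z .
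\]
Moreover, $u^2|_{z=0}\le C\int_{-1}^1(u_z^2+au^2)\dd z\le C\sqrt\tau\int\rho_1\tilde D\dd z$. It follows that $E\le C\tau\int\rho\tilde D$. Hence for some $\vartheta>0$,
\[
E'\le-\frac\vartheta\tau E+Ce^{-\epsilon_2\tau}.
\]
We integrate the derivative of $\tau^{-\vartheta}E$ over $t\in(-\infty,t_0]$ and obtain $E(t_0)\le Ce^{-\epsilon_2N}$. That is,
\[
\int e^{-|x|^2/4N}\E(t_0,x)\dd x\le CN^{n/2}e^{-\epsilon_2N}.
\]
Letting $N\to\infty$ shows that $\E(t_0)=0$. As $t_0$ was arbitrary, $u=\varphi=0$, and so $\sigma=\PP\varphi=0$.
\end{proof}

\section{The leading edge}\label{S6}

\subsection{Limits along the front}
We return to the Cauchy problem in the original coordinates.

\begin{lemma}\label{comp}
Let $m\in C^1[1,\infty)$ with $m'(t)\to c\ge2$, and set $\zeta=x_1-m(t)$. Assume that $A_0+I_0\le Ce^{-\lambda x_1}$, and that $A\le Ca(\zeta)$ for $\zeta\ge0$, $t\ge2$. Then for every $\nu<\lambda$ close to $\lambda$,
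\begin{equation}\label{Sbd}
S\le Ce^{-\nu\zeta}\qquad(t\ge1).
\end{equation}
If $t_j\to\infty$, then a subsequence of $(A,I)(t_j+t,m(t_j)e_1+x)$ converges locally uniformly to an entire solution that satisfies \eqref{hyp}. The same holds for a sequence of solutions that obey the assumptions uniformly.
\end{lemma}

\begin{proof}
We have $A\le Ce^{-\nu\zeta}$, and \eqref{Sbd} holds on finite time intervals by linear comparison.

Let $d<1$. Then $c\lambda-d\lambda^2=1+\kappa\lambda^2>1$. For $\nu$ close to $\lambda$ and large $t$, it follows that $\nu m'-d\nu^2-A\ge\epsilon>0$. So a large multiple of $e^{-\nu\zeta}$ is a supersolution of $I_t-d\Delta I-AI=A(A+r)$. For $d=1$, we apply the same barrier to $S_t-\Delta S=(1+r)A$.

Parabolic estimates now give compactness of $A$, and of $I$ if $d>0$. If $d=0$, then
\[
I(t)=I(t')e^{\int_{t'}^tA}+\int_{t'}^tA(A+r)(\tau)\,e^{\int_\tau^tA}\dd\tau .
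\]
In the shifted coordinates, \eqref{Sbd} shows that the first term is arbitrarily small on a compact set, if we fix $t'$ negative enough and let $j\to\infty$. So $I$ converges along with $A$. Finally, \eqref{hyp} follows from $m(t_j+t)-m(t_j)\to ct$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T3} (iii)}]
The function $W=e^{\lambda z}A$ is bounded by the maximum principle, so Lemma \ref{comp} applies with $m(t)=ct$. As in Step 2 of Lemma \ref{match},
\[
W(t)=e^{t(\partial_z^2+(c-2\lambda)\partial_z)}W(0)+O(e^{-\epsilon z}).
\]
The first term converges to $\alpha$ locally uniformly. By Theorem \ref{T1}, every limit of the solution is thus the claimed translate of the front. Large values of $z$ are controlled by \eqref{Sbd}.
\end{proof}

\subsection{The position of the critical front}
For the rest of the proof, we assume the hypotheses of Theorem \ref{T2}, and set
\[
c=2,\qquad k:=\frac{n+2}{2},\qquad m(t):=2t-k\log t .
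\]
We fix a unit vector $\theta$ and rotate it to $e_1$. All constants are independent of $\theta$. Let
\[
y=(y_1,y')=x-2te_1,\qquad \zeta=y_1+k\log t,\qquad V(t,y)=e^{y_1}A(t,x).
\]
Then $V_t=\Delta V-SV$ and $V(0,y)\le Ce^{-(\beta-1)|y|}$. The boundedness of $A$ and the heat kernel give, for $t\ge1$ and some $\epsilon>0$,
\begin{equation}\label{Vbd}
V\le Ct^{-k}e^{\zeta},\qquad V\le Ct^{-n/2}e^{-\epsilon|y|/\sqrt t}.
\end{equation}
A geometric mean with the second bound, with exponents $\frac34$ and $\frac14$, shows that for fixed $y_1$,
\begin{equation}\label{interp}
V\le Kt^{-k}\ \text{ for all }y'\quad\Longrightarrow\quad\int V\dd y'\le CK^{3/4}t^{-5/4}.
\end{equation}
We follow the first moment $M(t):=\int\zeta^+V\dd y$.

\begin{lemma}\label{moment}
For $t\ge2$,
\begin{equation}\label{upper}
A\le C(1+\zeta^+)e^{-\zeta},\qquad \int V\dd y\le Ct^{-1/4},\qquad \int\zeta^+SV\dd y\le Ct^{-5/4}.
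\end{equation}
As $t\to\infty$, $M(t)$ converges uniformly in $\theta$ to a positive continuous function $M_\infty(\theta)$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{Mprime}
M'=\int_{\zeta=0}V\dd y'+\frac kt\int_{\zeta>0}V\dd y-\int\zeta^+SV\dd y .
\end{equation}
By \eqref{Vbd} and \eqref{interp}, both $\int_{\zeta=0}V\dd y'$ and $\int_{\zeta<0}V\dd y$ are $O(t^{-5/4})$. Also $\int V\dd y'\le Ct^{-1/2}$. Splitting at $\zeta=t^{1/4}$, we get $\int V\dd y\le Ct^{-1/4}(1+M)$. Hence $M'\le Ct^{-5/4}(1+M)$. So $M$ is bounded, and the second bound in \eqref{upper} holds.

Fix $t\ge2$, and define
\begin{equation}\label{Wdef}
W(\tau,z,y'):=t^kV(\tau,z-k\log t,y').
\end{equation}
Then $W\le C$ on $\{z=0\}$ for all $\tau$. Applying (L3) on $[t/2,t]$ gives, for $z\ge0$,
\[
W(t)\le C+Cz\int(y_1+k\log t)^+V(t/2)\dd y\le C(1+z).
\]
This is the first bound in \eqref{upper}. Lemma \ref{comp} now gives \eqref{Sbd}, and we may take $\nu>\frac34$. The third bound follows from \eqref{Sbd} and \eqref{interp} with $K=C(1+\zeta)$.

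Thus $|M'|\le Ct^{-5/4}$ by \eqref{Mprime}. So $M$ converges uniformly in $\theta$, and the limit is continuous. For positivity, consider $M_1:=\int y_1^+V\dd y\le M$. On $\{y_1>0\}$, we have $S\le Ct^{-\nu k}$, so $M_1'\ge-Ct^{-\nu k}M_1$. Since $\nu k>1$ and $M_1(1)>0$, the function $M_1$ stays bounded away from zero.
\end{proof}

\begin{proposition}\label{edge}
Let $\alpha(\theta):=(4\pi)^{-n/2}M_\infty(\theta)$. There is a constant $C$ such that for every $z\ge0$,
\[
\limsup_{t\to\infty}\,\sup_\theta\big|e^zA\big(t,(m(t)+z)\theta\big)-\alpha(\theta)z\big|\le C .
\]
\end{proposition}

\begin{proof}
The first term is $W(t,z,0)$, with $W$ from \eqref{Wdef}. We apply (L3) on $[\sqrt t,t]$ with the source $SW$. The boundary contributes at most $C$.

For $\tau\in[t/2,t]$, \eqref{Sbd} and \eqref{upper} give $SW\le Ce^{-z/2}$. So this part of the source also contributes at most $C$. By the kernel bound in (L3), the source on $[\sqrt t,t/2]$ contributes at most
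\[
Cz\int_{\sqrt t}^\infty\!\int(\zeta^++k\log t)\,SV\dd y\dd\tau\le Cz\,t^{-1/8}\log t .
\]
Here we used \eqref{upper} and $\frac{\mathrm d}{\mathrm d\tau}\int V=-\int SV$.

It remains to evaluate $P_{t-\sqrt t}W(\sqrt t)$ at $(z,0)$. By \eqref{Vbd}, the region $|y|>t^{1/3}$ is negligible at time $\sqrt t$. On its complement, $t^k$ times the Dirichlet kernel equals $(4\pi)^{-n/2}z\,(y_1+k\log t)^+(1+o(1))$. Finally,
\[
\int(y_1+k\log t)^+V(\sqrt t)\dd y=M(\sqrt t)+O(t^{-1/8}\log t)\to M_\infty(\theta).\qedhere
\]
\end{proof}

\section{Concluding the proof of the main result}\label{S7}

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
Set $x_\infty:=\log\alpha$.

\textbf{Step 1: at the front and ahead of it.} Let $t_j\to\infty$ and $\theta_j\to\theta$, and rotate $\theta_j$ to $e_1$. By Lemmas \ref{comp} and \ref{moment}, a subsequence of the shifted solutions converges to an entire solution that satisfies \eqref{hyp}. By Proposition \ref{edge}, this limit obeys $|e^zA(0,ze_1)-\alpha(\theta)z|\le C$ for $z\ge0$. By Theorem \ref{T1}, it is therefore $(a,i)(z-x_\infty(\theta))$. In view of \eqref{Sbd}, it follows that for every $L$,
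\begin{equation}\label{ahead}
\sup_{|x|\ge m(t)-L}\big(|A-a(\xi)|+|I-i(\xi)|\big)\to0 .
\end{equation}

\textbf{Step 2: setup behind the front.} Write $\omega=\im$, and fix
\[
\delta=\frac{\omega-1}{3},\qquad\mu=\frac{\delta}{n+3},\qquad 0<\epsilon\le\frac\mu6 .
\]
By \eqref{ahead}, we can choose $L$ and then $T$ such that $\varrho(t):=m(t)-L$ has the following properties for $t\ge T$. It holds that $\varrho\ge1$ and $1\le\varrho'\le2$. On the sphere $|x|=\varrho(t)$, we have $A\le\epsilon$ and $|I-\omega|\le\epsilon$. In
\[
\Omega:=\{t\ge T,\ |x|\le\varrho(t)\},
\]
we have $a(\xi)\le\epsilon$ and $|i(\xi)-\omega|\le\epsilon$.

It suffices to show that $A$ and $I-\omega$ are eventually $O(\epsilon)$ in $\Omega$, where for $I$ we may omit a bounded set of $x$ if $d=0$. The function $\Psi:=\exp\big(\mu(\sqrt{1+|x|^2}-\varrho(t))\big)$ satisfies
\[
\Psi_t-\Delta\Psi+\delta\Psi\ge0,\qquad-\Psi_t+d\Delta\Psi\ge\mu\Psi .
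\]
Moreover, $\Psi\le3$ in $\Omega$, and $\Psi\ge1$ on the lateral boundary of $\Omega$.

\textbf{Step 3: lower bound for $I$.} If $d=0$, then $I$ increases in time, so $I\ge\omega-\epsilon$ in $\Omega\cap\{|x|\ge\varrho(T)\}$. If $d>0$, let $w_T$ solve $w_t=d\Delta w$, starting at time $T$ from the indicator function of $\{|x|\le\varrho(T)\}$. Then $\|w_T\|_\infty\to0$, and $I\ge\omega-\epsilon-\omega w_T$ in $\Omega$ by the maximum principle.

Hence the set $\mathcal B:=\Omega\cap\{I<1+\delta\}$ is bounded if $d>0$, and lies in $\{|x|\le\varrho(T)\}$ if $d=0$.

\textbf{Step 4: upper bound for $A$.} In $\Omega$, we have $A_t-\Delta A+\delta A\le2A\mathbf 1_{\mathcal B}$. Thus
\[
A\le\epsilon\Psi+A_1\quad\text{in }\Omega,
\]
where $A_1$ solves $(\partial_t-\Delta+\delta)A_1=2A\mathbf 1_{\mathcal B}$ on $\R^n$ with $A_1(T)=A(T)$. If $d>0$, then $A_1\le Ce^{-\delta t}$, with a constant that may depend on $\epsilon$.

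If $d=0$, let $U=\int_0^tA\dd\tau$. Integrating \eqref{Seq} gives $\Delta U=S-S(0)-(1+r)U$. For $t\ge1$, we have $I(t)\ge I(1)e^{U(t)-U(1)}$, and $I(1)$ is positive and continuous. So on each ball, $\Delta U\ge c_1U^2-c_2$ with constants $c_1,c_2>0$ that do not depend on $t$. By the Keller--Osserman estimate \cite{Ke,Os}, such an inequality bounds $U$ on every smaller ball, in terms of $c_1,c_2$ and the radii only. Hence $\int_0^\infty A\dd t$ is locally bounded.

The source of $A_1$ is therefore bounded, integrable, and supported in a fixed ball. By Duhamel's formula, $\|A_1(t)\|_\infty\to0$, and
\[
\int_T^\infty A_1\dd t=(\delta-\Delta)^{-1}\Big[A(T)+2\int_T^\infty A\mathbf 1_{\mathcal B}\dd t\Big]\to0\qquad\text{as }|x|\to\infty .
\]
In both cases, $\limsup_{t\to\infty}\sup_{|x|\le\varrho(t)}A\le3\epsilon$.

\textbf{Step 5: upper bound for $I$.} Let $C_0=r+\sup A$. The function $Y=I+C_0$ satisfies $Y_t\le d\Delta Y+AY$.

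If $d=0$, then $I_\infty$ is locally bounded by Step 4. For $|x|\ge\varrho(T)$, we integrate from the time at which $\varrho(t)=|x|$:
\[
I_\infty(x)+C_0\le(\omega+\epsilon+C_0)\exp\Big(\frac{3\epsilon}{\mu}+\int_T^\infty A_1(t,x)\dd t\Big).
\]
Hence $I_\infty\le\omega+O(\epsilon)$ for large $|x|$. Since $\omega=2$, this finishes the case $d=0$.

If $d>0$, let $\chi:=1+\frac{2\epsilon}{\mu}(3-\Psi)$. In $\Omega$, it takes values in $[1,2]$ and satisfies
\[
\chi_t-d\Delta\chi\ge2\epsilon\Psi\ge\epsilon\Psi\chi .
\]
So a multiple of $\chi\exp\int_T^t\|A_1\|_\infty$ is a supersolution for $Y$. Using this for one fixed $\epsilon$, together with \eqref{Sbd}, we see that $I$ is globally bounded. Thus there is a constant $C_1$, independent of $\epsilon$, such that $I\le C_1$ and $I_t-d\Delta I\le C_1(\epsilon\Psi+A_1)$ in $\Omega$. For $T'\ge T$, the maximum principle gives in $\Omega\cap\{t\ge T'\}$:
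\[
I\le\omega+\epsilon+C_1\Big(\chi-1+\int_{T'}^\infty\|A_1\|_\infty\dd\tau+w_{T'}\Big).
\]
We let $t\to\infty$ and then $T'\to\infty$. The limit superior of the right-hand side is at most $\omega+O(\epsilon)$.
\end{proof}

\section{Discussion and outlook}

\subsection{FKPP-waves}
The delay in Theorem \ref{T2} is the same as for the scalar FKPP-equation. There, it was found by Bramson \cite{Br} for $n=1$ and by G\"artner \cite{Ga} for $n\ge2$. Convergence with a direction-dependent shift is due to Roquejoffre, Rossi and Roussier-Michon \cite{RRR}. For a nonlocal FKPP-equation without comparison principle, the position of the front was determined by Bouin, Henderson and Ryzhik \cite{BHR}.

In System \eqref{PDE}, the parameters $r$ and $d$ enter the position only through the constant term
\[
x_\infty(\theta)=\log\lim_{t\to\infty}(4\pi)^{-n/2}\int\big(x\cdot\theta-m(t)\big)^+e^{x\cdot\theta-2t}A(t,x)\dd x .
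\]
Theorem \ref{T3} (iii) shows that the exponent $1$ in the hypothesis of Theorem \ref{T2} cannot be lowered.

\subsection{Open questions}
We have not determined the rate of convergence to the critical front. In particular, we do not recover the rate $t^{-3/2}$ that \cite{K2} gives for small perturbations. Nor do we treat data with the borderline decay $e^{-|x|}$. The case $d>1$ remains open, since both Proposition \ref{front} and Proposition \ref{lyap} use that $\kappa\ge0$.

\appendix
\section{Linear estimates}\label{lin}

\noindent\textbf{(L1)} Let $d_0\ge0$ and $b>0$, and let $f=f(z)\ge0$ be integrable. Then
\[
\frac1b\int_z^\infty f\le\int_0^\infty e^{\tau(d_0\Delta+b\partial_z)}f\dd\tau\le\frac1b\int_\R f .
\]
Indeed, the Green's function equals $1/b$ for $w>z$ and $e^{-b(z-w)/d_0}/b$ for $w<z$.

\medskip\noindent\textbf{(L2)} Let $w$ be an entire solution of $w_t=d_0\Delta w+cw_z+jw+f$, with constants $d_0\ge0$ and $j$. Assume that $|w|\le Ce^{-\nu_1z}$ and $|f|\le Ke^{-\nu_2z}$, where $d_0\nu^2-c\nu+j<0$ for $\nu=\nu_1,\nu_2$. Then $|w|\le C'Ke^{-\nu_2z}$.

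Indeed, the semigroup multiplies $e^{-\nu z}$ by $e^{(d_0\nu^2-c\nu+j)t}$. So we can send the initial time in Duhamel's formula to $-\infty$.

\medskip\noindent\textbf{(L3)} The Dirichlet heat semigroup $P_\tau$ of $\{z>0\}$ has the kernel
\[
(4\pi\tau)^{-n/2}e^{-((z-w)^2+|y'-w'|^2)/4\tau}\big(1-e^{-zw/\tau}\big)\le(4\pi)^{-n/2}\tau^{-(n+2)/2}zw .
\]
Let $W$ grow at most polynomially and solve $W_t=\Delta W-f$ in $[t_1,t_2]\times\{z>0\}$, with $0\le W\le K$ on $\{z=0\}$. Then
\[
W(t_2)=P_{t_2-t_1}W(t_1)+W_b-\int_{t_1}^{t_2}P_{t_2-\tau}f(\tau)\dd\tau,\qquad0\le W_b\le K .
\]
Moreover, $\int_0^\infty P_\tau e^{-\epsilon z}\dd\tau=\epsilon^{-2}(1-e^{-\epsilon z})\le\epsilon^{-2}$.

\section{Waves with a positive limit ahead}\label{resc}
For $K\in[0,1)$, substitute
\[
A=(1-K)\hat A,\qquad I=K+(1-K)\hat I,\qquad\hat t=(1-K)t,\qquad\hat x=\sqrt{1-K}\,x .
\]
Then $(\hat A,\hat I)$ solves \eqref{PDE} with the same $d$ and with $\hat r=(r+K)/(1-K)$. A wave with speed $c$ and $i(+\infty)=K$ becomes an invading front with speed $\hat c=c/\sqrt{1-K}$.

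The condition $\hat c\ge2$ reads $K\ge1-c^2/4$, and for $d=0$ we get $i(-\infty)=2-K$. This is the family of waves in \cite{K1}. For solutions with $I\ge K$, Theorems \ref{T1} and \ref{T3} thus apply to each of these waves. Theorem \ref{T2} applies whenever $A_0$ and $I_0-K\ge0$ decay like $e^{-\beta|x|}$ with $\beta>\sqrt{1-K}$.

\end{document}
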